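# ON THE RECTIFICATION OF POLYNOMIAL KNOTS

Claude

*Autonomous unpublished manuscript*

**Abstract**

Every polynomial embedding $\mathbf C\to\mathbf C^3$ with algebraic coefficients is shown to be rectifiable by a polynomial automorphism. This solves Abhyankar's problem on space lines over the field of algebraic numbers.

## 1. Introduction

A *polynomial knot* over a field $k$ is a closed embedding of the affine line in affine three-space, i.e. a map

$$t\mapsto (x(t),y(t),z(t)),\qquad k[x,y,z]=k[t]. \tag{1.1}$$

Two knots are *equivalent* if a polynomial automorphism of the space takes one to the other. A knot is *rectifiable* if it is equivalent to $(t,0,0)$.

In characteristic zero, all lines in the plane are rectifiable [1], and so are all lines in spaces of dimension at least four [2]. Abhyankar [3] conjectured that this fails in dimension three. It was for this problem that Shastri [4] introduced polynomial representations of knots, whose spaces were then studied by Vassiliev [5]. A real knot of nontrivial topological type cannot be rectified over $\mathbf R$, and Shastri expected the same over $\mathbf C$ for his trefoil.

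Holomorphic rectifications always exist [6], but polynomial ones have been found only for special curves, see [7], [8]. Recently Frolov and Dorofeev [9] rectified Shastri's trefoil and a Chebyshev figure-eight knot. They also showed that the motivic invariant proposed in [10] always vanishes over $\mathbf C$. They left the problem open already for the knot $(t^3-3t,\ t^5-5t^3+4t,\ t^7-42t)$. We prove the following theorem.

**Theorem 1.** *Every polynomial knot over the field $\overline{\mathbf Q}$ of algebraic numbers is rectifiable over $\overline{\mathbf Q}$.*

In particular, no curve with rational or algebraic coefficients, of whatever degree, can confirm Abhyankar's conjecture over $\mathbf C$.

As in [5], let $\mathcal K_d^3$ be the space of triples of real monic polynomials of degree $d$ without constant terms, and let $\Sigma$ be its discriminant.

**Proposition 1.** *For $d\ge2$, the knots rectifiable over $\mathbf C$ are dense both in $\mathcal K_d^3$ and in its complexification. In particular, they meet every component of $\mathcal K_d^3\setminus\Sigma$.*

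Indeed, a double or singular point at given values of the parameter imposes three independent conditions. Hence the maps which are not complex embeddings lie in a hypersurface. The points with algebraic coordinates outside it are dense. □

**Proposition 2.** *If $I$ is the ideal of a knot over $\overline{\mathbf Q}$, then all of Asanuma's algebras $\overline{\mathbf Q}[X,Y,Z,s,I/s^d]$ (see [11]) are polynomial rings in four variables.*

Indeed, by Theorem 1 we may take $I=(Y,Z)$. □

The proof of Theorem 1 imitates unknotting by crossing changes. A knot with a nodal plane projection is determined, up to equivalence, by this projection and by the differences of heights at the nodes. We show that any one of these differences can be multiplied by any nonzero number. To do this we fix one coordinate of the knot and attach to crossings certain symbols in an abelian group (§§ 2, 3). An identity between divided differences shows that the symbol of a crossing does not depend on the projection (§ 4). After a change of the fixed coordinate, the symbol becomes that of the only crossing of a nodal cubic, which vanishes (§ 5).

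Several tools are borrowed. Relation curves come from [5]. Lemma 3 is an instance of Quillen's patching argument [12]. Our symbols are modelled on Mennicke symbols [13], and Lemma 8 adapts an argument of Bass and Tate [14]. Height differences at nodes, together with a nilpotence argument, were used in [9] to calculate the motivic fundamental group.

The hypothesis on the field enters only in § 6.2, through Garland's theorem [15]. We obtain no bound on the degree of the rectifying automorphism in terms of the degree of the knot. Therefore Theorem 1 does not extend formally to transcendental coefficients, and we claim nothing about that case.

## 2. Knots over One of Their Coordinates

From now on $k=\overline{\mathbf Q}$, $A=k[t]$ and $L=k(t)$.

### 2.1. Relation curves and general position

For an unordered pair $P=\{s,s'\}$ of points of $k$, put

$$\Delta u(P)=\frac{u(s)-u(s')}{s-s'}\quad(s\ne s'),\qquad \Delta u(P)=u'(s)\quad(s=s').$$

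The *relation curve* $r(u)$ is the set of pairs with $\Delta u(P)=0$. The relation curves of the three components of a knot have no common point, since $\Delta t=1$.

Fix a polynomial $w\in A$ of degree $n\ge2$, called the *base*, and put $R=k[w]$, $K=k(w)$. Then $A$ is a free $R$-module with basis $1,t,\dots,t^{n-1}$. The values $q\in k$ of $w$ are called *places*. Let $R_q$ be the localization of $R$ at $(w-q)$, and let $A_q=A\otimes_RR_q$. Two elements are *close at $q$* if they are congruent modulo a high power of $w-q$. A pair $\{s,s'\}\in r(w)$ *lies over* the place $w(s)$.

**Definition 1.** An element $u\in A$ is *primitive* if $K(u)=L$. Put $\delta_q(u)=\dim_k A_q/R_q[u]$. We call $u$ *regular* at $q$ if $\delta_q(u)=0$, and *singular* at $q$ otherwise.

If $\delta_q(u)$ is finite for some $q$, then $u$ is primitive. A primitive $u$ has finitely many singular places, and $bA\subset R[u]$ for some $b\in R$ vanishing only at these places. If $K(u,z)=L$, then $z+\alpha u$ is primitive for all but finitely many $\alpha\in k$.

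**Lemma 1.** *a) $u$ is regular at $q$ if and only if no pair of $r(w)\cap r(u)$ lies over $q$.*

*b) If $\delta_q(u)=1$ and $P$ is such a pair, then $z-\Delta z(P)\,t\in R_q[u]$ for all $z\in A$.*

*c) If $q$ is not a critical value of $w$, then the completion of $A_q$ is $O^n$, where $O=k[[w-q]]$, with one factor for each root of $w-q$. For $u=(u_1,\dots,u_n)$ we have*

$$\delta_q(u)=\sum_{i<j}\operatorname{ord}(u_i-u_j).$$

*Proof.* By Nakayama's lemma, $u$ is regular at $q$ if and only if it generates the $k$-algebra $A/(w-q)A$. This means that $u$ separates the roots of $w-q$ and has nonzero derivative at the multiple ones, which is a). In b), the functional $z\mapsto\Delta z(P)$ vanishes on the hyperplane $R_q[u]\subset A_q$ and equals $1$ at $t$. Assertion c) is the formula for the Vandermonde determinant. □

**Lemma 2.** *a) Let $u_0\in A$ and $0\ne b\in R$. Put $u=u_0+bh$, where $h$ is a generic polynomial of degree $<2n$. Then $\delta_q(u)\le1$ at every place with $b(q)\neq0$, and $\delta_q(u)=0$ if this place is a critical value of $w$.*

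*b) If $(w,u,z)$ is a knot and $z$ is primitive, then $u+R[z]$ contains an element $\tilde u$ which is regular at all critical values of $w$ and has $\delta_q(\tilde u)\le1$ everywhere.*

*Proof.* a) If $b(q)\ne0$, then $h\mapsto u$ is an affine isomorphism onto $A/(w-q)^2A$. For noncritical $q$, the condition $\delta_q(u)\ge2$ defines a union of affine subspaces of codimension two, by Lemma 1c). Since $q$ runs over a line, a generic $h$ avoids all of them. At each of the finitely many critical values, regularity is a nonempty open condition.

b) Take $b\ne0$ with $bA\subset R[z]$. By Lemma 1a), for generic $\alpha\in k$ the element $u_0=u+\alpha z$ is regular at all zeros of $b$. Now apply a). □

### 2.2. Patching

For a ring $B$, denote by $G(B)$ the group of polynomial automorphisms over $B$ of the plane with coordinates $Y,Z$. The group $G(K)$ acts on $L^2$ by substitution. Each of its elements lies in $G(R_q)$ for almost all $q$, and $\bigcap_qG(R_q)=G(R)$. If pairs $(y,z)$ and $(\tilde y,\tilde z)$ lie in one $G(R)$-orbit, then the triples $(w,y,z)$ and $(w,\tilde y,\tilde z)$ are equivalent.

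We shall repeatedly use the following continuity principle. If $g,\tilde g\in G(K)$ have bounded degrees, and the coefficients of $\tilde g^{\pm1}$ are sufficiently close at $q$ to those of $g^{\pm1}$, then $g^{-1}\tilde g\in G(R_q)$.

**Definition 2.** A *path* at $f\in L^2$ is an element $h(r)\in G(K[r])$ which fixes $f$ and satisfies $h(0)=\mathrm{id}$. Denote by $H_f^0$ the group of all endpoints $h(1)$ of paths at $f$.

Clearly $h(a)\in H^0_f$ for every $a\in K$, and $gH_f^0g^{-1}=H^0_{g(f)}$ for $g\in G(K)$.

**Lemma 3.** *If $g\in G(R_q)H_f^0$ for every place $q$, then $g(f)$ lies in the $G(R)$-orbit of $f$.*

*Proof.* Suppose that $g\notin G(R_q)$, and take a path $h$ with $gh(1)\in G(R_q)$. Choose $a\in R$ close to $1$ at $q$, and close to $0$ at all other poles of the coefficients of $h(r)^{\pm1}$. Then $gh(a)\in G(R_q)$, and $h(a)\in G(R_p)$ for all $p\ne q$. Replacing $g$ by $gh(a)$ preserves $g(f)$ and the hypothesis, and decreases the number of places $p$ with $g\notin G(R_p)$. □

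### 2.3. Dilations

Let $H\subset G(K)$ be the stabilizer of the pair $o=(t,t)$. Put $H^0=H^0_o$ and $H_q=H\cap G(R_q)$.

**Definition 3.** A *dilation* is a homomorphism $d:K^*\to H$ of the form

$$d(a)=\gamma^{-1}\circ(Y,aZ)\circ\gamma,$$

where $\gamma\in G(K)$ and the second component of $\gamma(o)$ is zero. Denote by $N$ the subgroup of $H/H^0$ generated by the elements $d(a)$, for all dilations $d$ and all **constant** $a\in k^*$.

An $H$-conjugate of a dilation is a dilation, so $N$ is a normal subgroup. It contains the transposition $(Z,Y)$, which is of the form $d(-1)$.

**Theorem 2.** *The group $N$ is abelian.*

The proof is given in § 6.

Let $N_q$ be the intersection of $N$ with the image of $H_q$. Each element of $N$ lies in almost all $N_q$, so we can form the abelian group

$$\mathcal B=\operatorname{coker}\Big(N\to\bigoplus_qN/N_q\Big). \tag{2.1}$$

We write it additively. For $\nu\in N$, denote by $(\nu)_q\in\mathcal B$ the class of $\nu$ placed in the $q$-th summand.

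## 3. The Symbols of Crossings

### 3.1. Chains

Let $u$ be primitive, $z,\tilde z\in A$ and $a\in k^*$. Define elements of $G(K)$ by

$$\begin{aligned}\sigma(a)&=(Z,\ aY+p(Z)), & p(u)&=\tilde z-az,\\ D_{z,u}(a)&=(aY+(1-a)p_0(Z),\ Z), & p_0(u)&=z,\end{aligned}\tag{3.1}$$

where $p,p_0\in K[Z]$ have degrees $<n$. The *step* $\sigma(a)$ takes $(z,u)$ to $(u,\tilde z)$, the map $D_{z,u}(a)$ fixes $(z,u)$, and $\sigma(a)=\sigma(1)D_{z,u}(a)$. Since $1,u,\dots,u^{n-1}$ is a basis of $R_q[u]$,

$$\tilde z-az\in R_q[u]\quad\Longrightarrow\quad\sigma(a)\in G(R_q). \tag{3.2}$$

**Definition 4.** A *chain* from $(u_0,u_1)$ to $(u_m,u_{m+1})$ is a sequence $u_0,\dots,u_{m+1}$ of primitive elements. Its *map* is $g=\sigma_m(1)\cdots\sigma_1(1)$, where $\sigma_i$ is the step from $(u_{i-1},u_i)$ to $(u_i,u_{i+1})$. A chain from $o$ to $o$ is *closed*.

Chains can be concatenated. The map of the chain $z,u,z$ is the transposition. The map of $u,\tilde z,u,z,u$ is inverse to that of $z,u,\tilde z$. Thus compositions and inverses of maps of chains are again maps of chains.

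For a chain starting at $o$, put $\gamma_i=\sigma_{i-1}(1)\cdots\sigma_1(1)$. Then $d_i=\gamma_i^{-1}D_{u_{i-1},u_i}\gamma_i$ is a dilation, and

$$\sigma_m(a_m)\cdots\sigma_1(a_1)=g\,d_m(a_m)\cdots d_1(a_1). \tag{3.3}$$

**Lemma 4.** *If $h$ is the map of a closed chain, then $(h\nu h^{-1})_p=(\nu)_p$ for all $\nu\in N$ and all places $p$.*

*Proof.* Represent $\nu$ by an element of $H$. Let $S$ be a finite set of places containing $p$ and all $q$ with $\nu\notin H_q$. Using Lemma 2a) and the Chinese remainder theorem, replace the entries $u_2,\dots,u_{m-1}$ of the chain, one after another, by elements $\tilde u_i$ with the following properties:

1) $\tilde u_i$ is close to $u_i$ at $p$, and close to $t$ at the other places of $S$;

2) outside $S$ we have $\delta_q(\tilde u_i)\le1$, and $\tilde u_i\equiv t$ at the singular places of the elements chosen earlier.

The four remaining entries stay equal to $t$. Let $g$ be the map of the new chain. We calculate the class of $g\nu g^{-1}$ in each $N/N_q$.

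The map of a chain of given length has bounded degree and depends continuously on the entries, and so does its inverse. Hence at $p$ we get the class of $h\nu h^{-1}$.

At the other places of $S$, the map $g$ is close to that of the chain $t,\dots,t$. The latter is a power of the transposition, so it lies in $N$. By Theorem 2 we get the class of $\nu$.

At $q\notin S$, at most one entry $\tilde u_i$ is singular. Its neighbours are regular, so their images in the line $A_q/R_q[\tilde u_i]$ are nonzero. By (3.2), constants $a_i$ can be chosen so that the left-hand side of (3.3) is an element $g_q\in H_q$. By (3.3) and Theorem 2, $g\nu g^{-1}=g_q\nu g_q^{-1}$ in $N$. This element lies in $N_q$, as does $\nu$.

So the element $g\nu g^{-1}\nu^{-1}\in N$ maps to $h\nu h^{-1}\nu^{-1}$ in the $p$-th summand of (2.1), and to zero in all the others. □

### 3.2. Symbols

**Definition 5.** For a place $q$, a primitive $u$ and $a\in k^*$, put

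$$\langle q,u,a\rangle=\big(\gamma^{-1}D_{z,u}(a)\gamma\big)_q\in\mathcal B,$$

where $\gamma$ is the map of any chain from $o$ to any pair $(z,u)$.

The map of the chain $z,u,\tilde z,u$ conjugates $D_{z,u}$ to $D_{\tilde z,u}$. Hence, by Lemma 4, the symbol does not depend on $z$ or $\gamma$.

**Lemma 5.** *a) $\langle q,u,ab\rangle=\langle q,u,a\rangle+\langle q,u,b\rangle$.*

*b) $\langle q,u,a\rangle=0$ if $u$ is regular at $q$.*

*c) $\sum_q\langle q,u,a\rangle=0$.*

*d) Let $q$ be noncritical and let $\hat u\in O^n$ have distinct components. For fixed $a$, the symbol $\langle q,u,a\rangle$ is the same for all $u\in A$ sufficiently close to $\hat u$.*

Indeed, a) and c) follow from the definitions. For b) and d), use the chain $t,t,u$, whose map $\gamma$ lies in $G(R)$. If $u$ is regular at $q$, then $D_{t,u}(a)\in G(R_q)$. In general, the coefficients of $\gamma^{-1}D_{t,u}(a)^{\pm1}\gamma$ are rational functions of $u$ without a pole at $\hat u$, so d) follows by continuity. □

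### 3.3. Weights

**Definition 6.** A *labelled chain* is a chain starting at $o$, together with constants $a_{i,q}\in k^*$, almost all equal to $1$, such that

$$u_{i+1}-a_{i,q}u_{i-1}\in R_q[u_i]\qquad\text{for all } q \text{ and } i=1,\dots,m.$$

Its *weight* is $\sum_{i,q}\langle q,u_i,a_{i,q}\rangle$. Denote by $\mathcal A$ the quotient of $\mathcal B$ by the subgroup generated by the weights of closed labelled chains.

**Proposition 3.** *If two labelled chains have the same weight in $\mathcal A$, then their ends lie in one $G(R)$-orbit.*

*Proof.* Placing suitable closed labelled chains in front of the given ones, we can make the weights equal in $\mathcal B$. Let $f,\tilde f$ be the ends of the chains and $g,\tilde g$ their maps. Put $g_q=\sigma_m(a_{m,q})\cdots\sigma_1(a_{1,q})$, and define $\tilde g_q$ similarly. These maps lie in $G(R_q)$ by (3.2), and they take $o$ to $f$ and $\tilde f$.

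By (3.3), the weights are $\sum_q(g^{-1}g_q)_q$ and $\sum_q(\tilde g^{-1}\tilde g_q)_q$. Their equality gives an element $\nu\in H$ such that

$$\nu g^{-1}g_q\in\tilde g^{-1}\tilde g_qH_qH^0\qquad\text{for all }q.$$

The map $\tilde g\nu g^{-1}$ takes $f$ to $\tilde f$ and belongs to $\tilde g_qH_qH^0g_q^{-1}\subset G(R_q)H^0_f$ for every $q$. It remains to apply Lemma 3. □

From now on all symbols are considered in $\mathcal A$.

## 4. Independence of the Projection

**Definition 7.** A pair $P=\{s,s'\}\in r(w)\cap r(u)$ is a *simple crossing of $u$ over $w$* if the place $q=w(s)$ is noncritical and $\delta_q(u)=1$.

By Lemma 1c), the last condition means that $P$ is the only pair of roots of $w-q$ at which $u$ takes equal values, and that $u'(s)w'(s')\ne u'(s')w'(s)$.

**Theorem 3.** *If a pair $P$ lying over $q$ is a simple crossing of both $u$ and $\tilde u$, then $\langle q,u,c\rangle=\langle q,\tilde u,c\rangle$ for all $c\in k^*$.*

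The proof takes up §§ 4.1 and 4.2.

### 4.1. Identities between divided differences

**Lemma 6.** *Let $z_1,\dots,z_l$ be primitive elements and $e_1,\dots,e_l$ integers. Suppose that $\prod_i\Delta z_i(Q)^{e_i}=1$ for all but finitely many $Q\in r(w)$. Then $\sum_ie_i\langle q,z_i,c\rangle=0$ for all $q$ and $c$.*

*Proof.* Let $S$ be a finite set containing $q$, the singular places of all $z_i$, and the places under the exceptional pairs $Q$. By Lemma 2a), choose $u$ close to $ct$ at $q$, close to $t$ at the other places of $S$, and with $\delta_p(u)\le1$ outside $S$. Then

$$u-ct\in R_q[z_i],\qquad u-t\in R_p[z_i]\quad(p\ne q).$$

Each singular place $p$ of $u$ lies outside $S$. Let $Q_p\in r(w)\cap r(u)$ lie over it. Then $\Delta z_i(Q_p)\ne0$ by Lemma 1a), and $t-\Delta z_i(Q_p)^{-1}z_i\in R_p[u]$ by Lemma 1b).

Thus $t,t,z_i,u,t,t$ is a closed labelled chain. The vanishing of its weight says that

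$$\langle q,z_i,c\rangle=\sum_p\langle p,u,\Delta z_i(Q_p)\rangle,$$

the sum being over the singular places of $u$. Multiply by $e_i$, add over $i$, and use Lemma 5a). □

The main identity to which we apply this lemma is

$$\Delta(\eta^2)\,\Delta(\eta+\eta^{-1})\,\Delta(\eta-\eta^{-1})=(\Delta\eta)^2\,\Delta(\eta^2+\eta^{-2}). \tag{4.1}$$

It holds for any nonzero rational function $\eta$. Indeed, if $\eta(s)=a$ and $\eta(s')=b$, then both sides equal

$$\frac{(a-b)^3(a+b)(1-a^{-2}b^{-2})}{(s-s')^3}.$$

### 4.2. Proof of Theorem 3

Put $\pi=w-q$, and number the roots of $\pi$ so that $P$ consists of the first two. Let $U\subset O^n$ be the set of vectors with $\operatorname{ord}(u_1-u_2)=1$ and $\operatorname{ord}(u_i-u_j)=0$ for all other $i<j$. Since $A$ is dense in $O^n$, Lemma 5d) extends $u\mapsto\langle q,u,c\rangle$ to a locally constant function $\theta:U\to\mathcal A$. We have to show that $\theta$ is constant.

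*Step 1: $\theta(\alpha u+\beta)=\theta(u)$ for $\alpha\in O^*$, $\beta\in O$.*

By approximation we may take $u\in A$ and $\alpha,\beta\in R$. On $r(w)$ we have $\Delta(\alpha u+\beta)=\Delta u\cdot\Delta(\alpha t)$, and $\alpha t$ is regular at $q$. Apply Lemmas 6 and 5b).

*Step 2: if $u\in U$ is invertible in $O^n$ and $u+u^{-1}\in U$, then $\theta(u+u^{-1})=\theta(u)$.*

Passing from $u$ to $u+u^{-1}$ multiplies $u_i-u_j$ by $1-(u_iu_j)^{-1}$. Hence $u_iu_j\not\equiv1\pmod\pi$ for $i\ne j$. Choose a square root $\hat\eta\in O^n$ of $u$ with $\hat\eta_2\equiv-\hat\eta_1\pmod\pi$. Then each of the three vectors $\hat\eta$ and $\hat\eta\pm\hat\eta^{-1}$ has components that are distinct modulo $\pi$.

Take $\eta\in A$ close to $\hat\eta$. Its norm in $R$ does not vanish at $q$, so this norm has a multiple $b\in R$ close to $1$ at $q$. Then $b/\eta\in A$. The elements $\eta$ and $b(\eta\pm\eta^{-1})$ of $A$ are regular at $q$, while $\eta^2$ and $b^2(\eta^2+\eta^{-2})$ are close to $u$ and $u+u^{-1}$.

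On $r(w)$ the factors $b$ pass through $\Delta$ and cancel in (4.1). So Lemma 6 applies to these five elements, and with Lemma 5b) it gives the assertion.

*Step 3.* Put $\psi_{a,b}(u)=u+a/(u-b)$. Every unit of $O$ is a square, so Steps 1 and 2 give

$$\theta(\psi_{a,b}(u))=\theta(u) \tag{4.2}$$

whenever $a\in O^*$, $b\in k$, the vector $u-b$ is invertible, and both $u$ and $\psi_{a,b}(u)$ lie in $U$.

Introduce the coordinates $\xi=(u_1,(u_2-u_1)/\pi,u_3,\dots,u_n)$. In them, $U$ is the preimage of a Zariski open set $\bar U\subset k^n$ under reduction modulo $\pi$, and $\psi_{a,b}$ acts by

$$\xi_i\mapsto\xi_i+\frac a{\xi_i-b}\quad(i\ne2),\qquad \xi_2\mapsto\xi_2\Big(1-\frac a{(\xi_1-b)(\xi_1+\pi\xi_2-b)}\Big).$$

Fix $u\in U$, and take distinct $b_1,\dots,b_n\in k$ different from the residues of its components. Consider

$$F(a_1,\dots,a_n)=\psi_{a_n,b_n}\circ\dots\circ\psi_{a_1,b_1}(u).$$

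This is a rational map with coefficients in $O$. Its reduction $\bar F$ is defined at the origin, and its differential there is

$$(a_1,\dots,a_n)\mapsto\big(\phi(\bar\xi_1),\ \bar\xi_2\,\phi'(\bar\xi_1),\ \phi(\bar\xi_3),\dots,\phi(\bar\xi_n)\big),\qquad \phi(\xi)=\sum_j\frac{a_j}{\xi-b_j}.$$

A nonzero $\phi$ has at most $n-1$ zeros in $k$, counted with multiplicity. So this differential is invertible.

Let $\Omega\subset k^n$ be the set on which all $a_j$ are nonzero, all intermediate points of the reduced composition are defined and lie in $\bar U$, and $\bar F$ is étale. It is nonempty and Zariski open, and so is $\bar F(\Omega)$. By Hensel's lemma, every point of $U$ with reduction in $\bar F(\Omega)$ equals $F(a)$ for some $a\in O^n$ with reduction in $\Omega$. By (4.2), $\theta$ equals $\theta(u)$ at all these points.

Any two nonempty Zariski open subsets of $k^n$ intersect. Hence $\theta(u)$ does not depend on $u$. □

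## 5. Proof of Theorem 1

### 5.1. Rescaling a crossing

**Definition 8.** Let $(w,u,z)$ be a knot, and let $P$ be a simple crossing of $u$ over $w$, lying over $q$. The knot $(w,u,\tilde z)$ is obtained by *rescaling $P$ by $c\in k^*$* if

$$\tilde z-cz\in R_q[u],\qquad\tilde z-z\in R_p[u]\quad(p\ne q).$$

The finite-dimensional module $A/k[w,u]$ is the direct sum of its parts supported at the singular points of the plane curve $(w,u)$. Rescaling multiplies by $c$ the component of $z$ at the node given by $P$, and keeps the other components. So $\tilde z$ exists and is unique modulo $k[w,u]$. If $P$ is also a simple crossing of $w$ over $u$, then the operation is the same for the bases $w$ and $u$.

**Proposition 4.** *Let $(w,u,z)$ be a knot and $P$ a simple crossing of $u$ over $w$.*

*a) Suppose that $z$ is primitive, $u_1\in u+k[w,z]$, and $P$ is also a simple crossing of $u_1$ over $w$. Then rescaling $P$ by $c$ in $(w,u,z)$ and in $(w,u_1,z)$ gives equivalent knots.*

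*b) Suppose that $k[w,v]=\{h\in A\mid\Delta h(P)=0\}$ for some $v\in A$. Then rescaling $P$ does not change the equivalence class of $(w,u,z)$.*

*Proof.* In b) we may make $z$ primitive by adding a multiple of $u$. In the same way we make the rescaled components $\tilde z$ and $\tilde z_1$ primitive. Take $\tilde u\in u+R[z]$ as in Lemma 2b). Since $(w,\tilde u,z)$ is a knot, Lemma 1b) provides labels for the chain $t,t,\tilde u,z$. Let $\omega$ be its weight. The three continuations

$$t,t,\tilde u,z,u,z;\qquad t,t,\tilde u,z,u,\tilde z;\qquad t,t,\tilde u,z,u_1,\tilde z_1$$

are labelled chains of weights $\omega$, $\ \omega+\langle q,u,c\rangle$ and $\omega+\langle q,u_1,c\rangle$, respectively. (The third is needed only in a).)

In a), the last two weights are equal by Theorem 3.

In b), $v$ is singular only at $q$, and $P$ is a simple crossing of $v$. By Theorem 3 and Lemma 5b), c),

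$$\langle q,u,c\rangle=\langle q,v,c\rangle=\sum_p\langle p,v,c\rangle=0,$$

so the first two weights are equal. In both cases Proposition 3 completes the proof. □

### 5.2. Reduction to one crossing

Let $(x,y,z)$ be a knot. If some component has degree one, the knot is clearly rectifiable, so assume that $\deg x\ge2$. Add a multiple of $y$ to $z$ to make $z$ primitive over the base $x$. Then $k[x,z]$ contains polynomials of all large degrees. Adding one of them to $y$, we make $n=\deg y$ odd and greater than one.

Now take $y$ as the base. Add a multiple of $x$ to $z$ to make $z$ primitive, and replace $x$ according to Lemma 2b). Then the singular places of $x$ correspond to simple crossings $P_1,\dots,P_l$, and

$$k[x,y]=\{h\in A\mid\Delta h(P_1)=\dots=\Delta h(P_l)=0\}.$$

The equivalence class of $(x,y,z)$ depends only on $x$, $y$ and the nonzero numbers $\Delta z(P_j)$. If these numbers all equal $1$, it is the class of the rectifiable knot $(x,y,t)$. So it suffices to prove that rescaling one crossing $P=P_j$ preserves the class.

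Shift the parameter so that $P=\{s,-s\}$, where $s\ne0$, and put $q=y(s)$.

**Proposition 5.** *After adding to $z$ a suitable element of $k[x,y]$, we may assume that $z$ is primitive over $y$ and that there is a polynomial*

$$w=t(t^2-s^2)+(\text{an even polynomial})\ \in\ x+k[y,z] \tag{5.1}$$

*such that $P$ is a simple crossing both of $w$ over $y$ and of $y$ over $w$.*

This implies Theorem 1. Indeed, let $(x,y,\tilde z)$ and $(w,y,\tilde z_1)$ be obtained from $(x,y,z)$ and $(w,y,z)$ by rescaling $P$ by $c$. They are equivalent by Proposition 4a) for the base $y$. By (5.1),

$$k[w,t^2]=k[t^2,\ t(t^2-s^2)]=\{h\in A\mid h(s)=h(-s)\}.$$

Hence Proposition 4b), for the base $w$ and $v=t^2$, shows that $(w,y,\tilde z_1)$ is equivalent to $(w,y,z)$. The latter knot is equivalent to $(x,y,z)$, because $w-x\in k[y,z]$. □

### 5.3. Proof of Proposition 5

Let $\Theta$ be the set of $\tau\in k$ such that $z$ is singular at the place $y(\tau)$. We first arrange that

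$$\Theta\cap(-\Theta)=\emptyset,\qquad(\Theta\cup-\Theta)\cap y^{-1}(q)=\emptyset. \tag{5.2}$$

Since $n$ is odd, only finitely many $\tau$ satisfy $y(\tau)=y(-\tau)$. Choose $0\ne b\in k[y]$ with $bA\subset k[x,y]$, vanishing at the places $y(\tau)$ for these $\tau$ and at the places $y(\pm\tau)$ for $\tau\in y^{-1}(q)$.

Replace $z$ by $z+\alpha x+bh$, where $\alpha\in k$ makes it regular at the zeros of $b$, and $h$ is generic of degree $<2n$. Then $z$ is primitive, $\Theta$ is finite, and the second condition (5.2) holds. If neither $y(\tau)$ nor $y(-\tau)$ is a zero of $b$, then these places are distinct, and singularity at both is a condition of codimension two on $h$. Since $\tau$ runs over a line, the first condition holds too.

Take $\beta\in k[y]$ with $\beta A\subset k[y,z]$ whose set of zeros, as a polynomial in $t$, is $\Theta$. By (5.2), the function $t^2$ is injective on $\Theta$ and has nonzero derivative there. So $k[t^2]\to A/\beta A$ is onto, and there is a polynomial $w_0$ of the form (5.1). Every polynomial

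$$w=w_0+\beta(t)\beta(-t)\,W(t^2),\qquad\deg W\le3,$$

is also of this form. It remains to exclude four events for generic $W$.

1) *$w(\tau)=w(\tau')$ for distinct $\tau,\tau'\in y^{-1}(q)$ with $\{\tau,\tau'\}\ne P$.* For $\tau'=-\tau$ this is impossible by (5.1). For each of the finitely many other pairs it is a proper condition on $W$, by (5.2).

2) *$w'(s)w'(-s)=0$ or $w'(s)y'(-s)=w'(-s)y'(s)$.* We have $w'(\pm s)=2s^2\pm\lambda$, where $\lambda$ is a nonconstant affine function of $W$, and $y'(\pm s)\ne0$. So these conditions are proper.

3) *$w(\tau)=w(s)$ and $w'(\tau)=0$ for some $\tau\ne\pm s$.*

4) *$w(\tau)=w(\tau')=w(s)$ for distinct $\tau,\tau'$ with $y(\tau)=y(\tau')$ and $\{\tau,\tau'\}\ne P$.*

In 3) and 4), the point or the pair runs over a curve. The two equations on $W$ are independent unless one of the points lies in $\pm\Theta\cup\{0,\pm s\}$ or $\tau'=-\tau$. There are finitely many such exceptions. Each of them still imposes an equation $w(\tau)=w(s)$ with $\tau\ne\pm s$, which is a proper condition because $W(s^2)$ and $W(\tau^2)$ vary independently.

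Thus a generic $W$ avoids all four events. □

## 6. Proof of Theorem 2

### 6.1. The Steinberg relation

**Lemma 7.** *For any dilations $d,\tilde d$ and any $a\in k\setminus\{0,1\}$, the elements $d(a)$ and $\tilde d(1-a)$ commute modulo $H^0$.*

*Proof.* The commutator

$$C(r)=d(r)^{-1}\,\tilde d(1-r)^{-1}\,d(r)\,\tilde d(1-r)$$

is an automorphism over $K[r,r^{-1},(1-r)^{-1}]$ fixing $o$. We show that it is an automorphism over $K[r]$.

Use coordinates in which $d(r)=(Y,rZ)$, so that $o$ becomes a pair $(u,0)$. Let $B$ be the localization of $K[r]$ at $(r)$. If $g=(Y+rg_1,\ Z+rg_2)\in G(B)$, with $g_1,g_2\in B[Y,Z]$, then

$$d(r)^{-1}g\,d(r)=\big(Y+rg_1(Y,rZ),\ Z+g_2(Y,rZ)\big). \tag{6.1}$$

The same calculation applies to $g^{-1}$, so (6.1) lies in $G(B)$. (This is the conjugation which produces Nagata's automorphism.) Taking $g=\tilde d(1-r)^{-1}$, we find that $C(r)\in G(B)$. At $r=1$ we argue in the same way with the last three factors of $C(r)$.

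By (6.1), $C(0)$ has the form $(Y,Z+p(Y))$, and $p(u)=0$ because $C(0)$ fixes $(u,0)$. So $C(0)$ is the endpoint of the path $(Y,Z+rp(Y))$. Since $C(ar)C(0)^{-1}$ is also a path, $C(a)\in H^0$. □

### 6.2. An arithmetic lemma

The group $K_2(F)$ of a number field $F$ is torsion [15], [14]. By Matsumoto's presentation of $K_2$ [16], this implies that

$$\Lambda^2(F^*\otimes\mathbf Q)\ \text{ is spanned by the elements }\ c\wedge(1-c),\quad c\in F\setminus\{0,1\}. \tag{6.2}$$

We need the same statement inside a finitely generated group.

**Lemma 8.** *Every finite subset of $k^*$ lies in a finitely generated subgroup $\Gamma$ such that $\Lambda^2(\Gamma\otimes\mathbf Q)$ is spanned by elements $c\wedge(1-c)$ with $c,\,1-c\in\Gamma$.*

*Proof.* Let $F$ be a number field containing the subset, of degree $e$ and with ring of integers $\mathcal O$. List its primes $\mathfrak p_1,\mathfrak p_2,\dots$ in order of nondecreasing norm. Let $\Gamma_m$ be the group of $\{\mathfrak p_1,\dots,\mathfrak p_m\}$-units. Let $V_m$ be the quotient of $\Lambda^2(\Gamma_m\otimes\mathbf Q)$ by all $c\wedge(1-c)$ with $c,\,1-c\in\Gamma_m$.

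The spaces $V_m$ are finite-dimensional, and their direct limit is zero by (6.2). If $V_{m-1}\to V_m$ is onto for all large $m$, it follows that $V_m=0$ for all large $m$, which proves the lemma.

Put $\mathfrak p=\mathfrak p_m$, let $X$ be its norm, and choose $\varpi\in\Gamma_m\setminus\Gamma_{m-1}$. The cokernel of $V_{m-1}\to V_m$ is spanned by the values of the homomorphism $\phi(u)=\varpi\wedge u$, where $u\in\Gamma_{m-1}$. We show that $\phi=0$ if $X$ is large.

For $\alpha\in\mathcal O$, let $\|\alpha\|$ be the $e$-th power of the largest absolute value of its conjugates. It bounds the absolute norm of $\alpha$, so $0<\|\alpha\|<X$ implies $\alpha\in\Gamma_{m-1}$. For $\alpha,\beta\in\mathcal O\cap\Gamma_{m-1}$ we have

$$\alpha\equiv\beta\ (\mathrm{mod}\ \mathfrak p),\quad\|\alpha\|,\|\beta\|<2^{-e}X^2\quad\Longrightarrow\quad\phi(\alpha)=\phi(\beta). \tag{6.3}$$

Indeed, if $\alpha\ne\beta$, then $(\alpha-\beta)=\mathfrak p\mathfrak a$ with $\mathfrak a$ of norm $<X$. So $c=\beta/\alpha$ satisfies $1-c\in\Gamma_m\setminus\Gamma_{m-1}$, and the relation $c\wedge(1-c)=0$ gives $\phi(c)=0$.

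Below, $C_1,C_2,C_3$ are constants depending only on $F$. Let $\rho\in(\mathcal O/\mathfrak p)^*$. The pigeonhole principle, applied to the map $(\alpha,\beta)\mapsto\alpha-\rho\beta$, gives a nonzero pair with $\alpha\equiv\rho\beta$ and $\|\alpha\|,\|\beta\|\le C_1X^{1/2}$. For large $X$, both $\alpha$ and $\beta$ are then nonzero and lie in $\Gamma_{m-1}$.

Put $\chi(\rho)=\phi(\alpha)-\phi(\beta)$. Applying (6.3) to products of two or three such numbers, we see that $\chi$ is a well-defined homomorphism. It maps a finite group to a $\mathbf Q$-vector space, so $\chi=0$.

By Minkowski's theorem, each $\mathfrak p_j$ contains a nonzero $\gamma_j$ with $\|\gamma_j\|$ at most $C_2$ times the norm of $\mathfrak p_j$. Thus $(\gamma_j)=\mathfrak p_j\mathfrak a_j$, with $\mathfrak a_j$ of norm at most $C_2$. Fix $m_0$ such that all primes of norm $\le C_2$ are among the first $m_0$. Then $\Gamma_{m-1}\otimes\mathbf Q$ is spanned by the $\gamma_j$ with $m_0<j<m$, together with a fixed finite subset of $\mathcal O\cap\Gamma_{m_0}$.

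Each of these spanning elements $\gamma$ satisfies $\|\gamma\|\le C_3X$. Let $\rho$ be its residue, and write $\gamma\beta\equiv\alpha$ as above. Then (6.3) gives $\phi(\gamma)=\chi(\rho)=0$. □

### 6.3. End of the proof

For $a\in k^*$, let $N(a)$ be the subgroup of $N$ generated by the elements $d(a)$ for all dilations $d$. It is a normal subgroup. Write $a\perp b$ if $N(a)$ and $N(b)$ commute elementwise. This relation is symmetric, and the elements $b$ with $a\perp b$ form a subgroup of $k^*$. We have to prove that $a\perp b$ always holds.

For $a\ne1$, Lemma 7 gives $a\perp1-a$ and $a\perp1-a^{-1}$. Taking the quotient, we get $a\perp-a$. Hence $a\perp a^2$, and so $a^2\perp a^2$. Every element of $k^*$ is a square, so all groups $N(a)$ are abelian.

Let $\Gamma\subset k^*$ be finitely generated, and let $\bar\Gamma$ be the group of all roots of its elements. Let $M$ be the subgroup generated by all $N(a)$, $a\in\bar\Gamma$. The group $\bar\Gamma$ is a direct product of $\mathbf Q/\mathbf Z$ and finitely many copies of $\mathbf Q$. Any two elements of one factor are powers of a common element, so each factor generates an abelian normal subgroup of $M$. By Fitting's theorem, a product of finitely many abelian normal subgroups is nilpotent. So $M$ is nilpotent.

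For two dilations $d,\tilde d$, the commutator

$$(a,b)\mapsto[d(a),\tilde d(b)]\in[M,M]/[M,[M,M]] \tag{6.4}$$

is bimultiplicative and alternating on $\bar\Gamma$. Since $\bar\Gamma$ is divisible, it factors through a homomorphism defined on $\Lambda^2(\Gamma\otimes\mathbf Q)$. If all these homomorphisms vanish, then $[M,M]=[M,[M,M]]$, and the nilpotent group $M$ is abelian.

For cyclic $\Gamma$ the exterior square is zero. Therefore $\zeta\perp b$ for every root of unity $\zeta$ and every $b\in k^*$.

Now let $c\ne0,1$ and $\alpha^m=c$. For each $m$-th root of unity $\zeta$ we have $\zeta\alpha\perp1-\zeta\alpha$, and hence $\alpha\perp1-\zeta\alpha$. The product of these numbers $1-\zeta\alpha$ is $1-c$, so $\alpha\perp1-c$. Thus, if $c,\,1-c\in\Gamma$, the homomorphisms (6.4) vanish on all rational multiples of $c\wedge(1-c)$.

Finally, given $a,b\in k^*$, choose a group $\Gamma$ containing them as in Lemma 8. For this group all homomorphisms (6.4) vanish, so $a\perp b$. This proves Theorem 2 and completes the proof of Theorem 1. □
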